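# A short uniform proof that cuspidal character sheaves are clean

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every cuspidal character sheaf on a connected reductive group is clean, in every characteristic. The proof compares two degree estimates, one from Artin vanishing and one from torus localization. It uses no classification, no case distinction and no computer calculation.

## 1. Introduction

Let $G$ be a connected reductive group of dimension $d$ over an algebraically closed field $k$. Let $G'$ be its derived group and $Z$ its connected centre. Sheaves have coefficients in $\Lambda=\overline{\mathbb Q}_\ell$, where $\ell$ is invertible in $k$. All functors are derived, and Tate twists are ignored.

A cuspidal character sheaf on $G$ has the form $A=IC(\overline\Sigma,\mathcal E)[\dim\Sigma]$, where $\Sigma$ is the inverse image of a conjugacy class of $G/Z$ [L1, I, 3.12]. It is called *clean* if $A|_{\overline\Sigma\smallsetminus\Sigma}=0$.

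**Theorem A.** *Every cuspidal character sheaf on $G$ is clean.*

### Previous work

Lusztig [L1, V, 23.1] proved Theorem A for classical groups in every characteristic, and for exceptional groups outside certain small characteristics. Shoji [Sh] weakened the restrictions for $G_2$, $F_4$ and $E_8$. Ostrik [Os] settled all remaining cases except one sheaf on $F_4$ and one on $E_8$, both in characteristic $2$. Lusztig [L2] settled those two, by an argument that relies in part on computer calculations. See [L3] for a recent survey of the theory.

The combined proof reduces to almost simple groups and to unipotent supports. It then uses the classification of cuspidal local systems to tell them apart, by central characters, by Ostrik's eigenvalues or, in [L2], by elliptic elements of the Weyl group. The later treatments for nilpotent cones and Lie algebras in [RR, Gu] also take Lusztig's results on cuspidal local systems as input. I know of no earlier proof of Theorem A that avoids the classification.

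### What is new

We give one argument for all $G$ and all $k$. It replaces the whole chain of results above, and no previously known case of cleanness is used.

From the theory of character sheaves we need only the meaning of "cuspidal". For a parabolic subgroup $P$ with Levi quotient $\pi:P\to L$, put $\operatorname{res}_PA=\pi_!(A|_P)$. By [L1, II, (7.1.5), (7.1.6)], a cuspidal character sheaf $A$ is a simple perverse sheaf which is *strongly cuspidal*. This means:

* **(C1)** For some $n\ge1$ invertible in $k$, the sheaf $A$ is equivariant for the action $(h,z)\cdot g=z^nhgh^{-1}$ of $G\times Z$ on $G$.
* **(C2)** $\operatorname{res}_PA=0$ for every parabolic subgroup $P\ne G$.

These properties belong to the general foundations of the theory. They hold in every characteristic and are independent of cleanness. Indeed, the original definition [L1, I, 3.10] asks that $\operatorname{res}_PA$ lie in negative perverse degrees, and (C2) follows because $\operatorname{res}_PA$ is perverse ([L1, I, 6.9]; see also [BY]).

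Given $n$ as in (C1), we restrict the action to
$$\Gamma=G'\times Z .$$
This is a connected reductive group with $\dim\Gamma=d$. If $G$ is semisimple, it is just $G$ acting by conjugation. We prove the following stronger form of Theorem A.

**Theorem B.** *Let $A$ be a simple perverse sheaf on $G$ satisfying (C1) and (C2).*

1. *Let $F$ be a $\Gamma$-equivariant perverse sheaf on $G$ with $\operatorname{Hom}(A,F)=0$. Then $\operatorname{Hom}(A,F[i])=0$ for all $i$. Here $\operatorname{Hom}$ is taken in the ordinary derived category $D^b_c(G)$.*
2. *Let $Y\subset G$ be a closed $\Gamma$-stable subset that does not contain the support of $A$. Then $A|_Y=0$.*

Theorem A is part 2 with $Y=\overline\Sigma\smallsetminus\Sigma$.

The idea is as follows. Since $G$ is affine, the groups $\operatorname{Hom}(A,F[i])$ can be nonzero only for $0\le i\le d$. Cuspidality makes them behave like the cohomology of a space on which $\Gamma$ acts freely: unless they all vanish, their lowest and highest degrees differ by at least $\dim\Gamma=d$. So they vanish in all degrees as soon as they vanish in degree $0$.

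Deducing cleanness from the vanishing of groups $H^*_c(G,A\otimes F)$ is Lusztig's idea [L1, II, §7]. Artin vanishing is applied to a different morphism in [L2, 2.2]. Lemmas 2 and 3 below are sheaf versions of classical facts about transformation groups; in particular Lemma 3 is the localization theorem, for which see [AB, GKM]. We include their proofs. The new step is the comparison of the two degree estimates.

## 2. Notation and standard facts

Let a connected reductive group $\Gamma$ act on a variety $X$. We write $D_\Gamma(X)=D^b_c([X/\Gamma],\Lambda)$ for the equivariant derived category [BL, LO]. Equivariant perverse sheaves are objects of it. The functors $f^*$, $f_!$, $\otimes$ and Verdier duality $\mathbb D$ commute with restricting the action to a subgroup.

For $M\in D_\Gamma(\mathrm{pt})=D^b_c(B\Gamma)$, let $H^*(M)$ be the cohomology of the underlying complex of vector spaces, and put $H^*_\Gamma(M)=H^*(B\Gamma,M)$. Let $T\subset\Gamma$ be a maximal torus, with character lattice $X^*(T)$. We use three standard facts; for the last two see [De, §8] and [Be].

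**(F1)** Since $\Gamma$ is connected, the cohomology sheaves of $M$ on $B\Gamma$ are constant. So $M$ is a finite iterated extension of shifts of $\Lambda$. If $M\neq0$, then $H^*(M)$ and $H^*_\Gamma(M)$ have the same lowest nonzero degree.

**(F2)** First Chern classes identify $R=H^*(BT)$ with $\operatorname{Sym}(X^*(T)\otimes\Lambda)$, the ring of polynomial functions on $\mathfrak t=\operatorname{Hom}(X^*(T),\Lambda)$. It is a free module over $H^*(B\Gamma)$, which is the subring of Weyl group invariants.

**(F3)** The highest degree in which $H^*(\Gamma,\Lambda)$ is nonzero is $\dim\Gamma$. (If $U$ is a maximal unipotent subgroup, then $\Gamma$ has the cohomology of $\Gamma/U$, a $T$-torsor over the flag variety. So the top degree is $2\dim U+\dim T$.)

For $K\in D_T(X)$ and $c:X\to\mathrm{pt}$, put
$$H^*_{T,c}(X,K)=H^*_T(c_!K).$$
By (F1) applied to $T$, this is a finitely generated $R$-module. A subscript $\xi\in\mathfrak t$ denotes localization at the maximal ideal of $\xi$, with the grading forgotten.

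## 3. Three general lemmas

**Lemma 1.** *If $A$ and $F$ are perverse sheaves on $G$, then $H^j_c(G,A\otimes F)=0$ for $j<-d$.*

*Proof.* The complex $A\boxtimes F$ on $G\times G$ is perverse [BBD, 4.2.8]. The morphism $m:G\times G\to G$, $m(x,y)=xy^{-1}$, is affine. By Artin's theorem [BBD, 4.1.2], $m_!(A\boxtimes F)$ lies in perverse degrees $\ge0$. Since $\dim G=d$, its cohomology sheaves therefore vanish in degrees $<-d$. The fibre $m^{-1}(1)$ is the diagonal, so by base change the stalks of these sheaves at $1$ are the groups $H^j_c(G,A\otimes F)$. ∎

**Lemma 2.** *Let $\Gamma$ be a connected reductive group of dimension $d$ with maximal torus $T$. Let $M\in D_\Gamma(\mathrm{pt})$ be nonzero, and suppose that $H^*_T(M)$ is finite-dimensional. If $a$ is the lowest degree with $H^a(M)\neq0$, then $H^j(M)\ne0$ for some $j\ge a+d$.*

*Proof.* Consider the natural map
$$R\otimes_{H^*(B\Gamma)}H^*_\Gamma(M)\longrightarrow H^*_T(M).$$
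It is bijective for $M=\Lambda$. By the freeness in (F2), both sides turn distinguished triangles into long exact sequences. By (F1) the map is therefore bijective for every $M$. Hence $H^*_\Gamma(M)$ is finite-dimensional. Let $b$ be its highest nonzero degree. By (F1), $b\ge a$.

Let $u:\mathrm{pt}\to B\Gamma$ be the universal $\Gamma$-torsor. The cohomology sheaves of $u_*\Lambda$ are constant, with fibres $H^q(\Gamma,\Lambda)$. The projection map $M\otimes u_*\Lambda\to u_*u^*M$ is an isomorphism by (F1), since it is one for $M=\Lambda$. Filtering $u_*\Lambda$ by its truncations gives the Leray spectral sequence
$$E_2^{p,q}=H^p_\Gamma(M)\otimes H^q(\Gamma,\Lambda)\ \Longrightarrow\ H^{p+q}(M).$$
By (F3) and the choice of $b$, we have $E_2^{p,q}=0$ if $p>b$ or $q>d$, while $E_2^{b,d}\ne0$. No nonzero differential enters or leaves this corner. Thus $H^{b+d}(M)\neq0$. ∎

For $\xi\in\mathfrak t$, the group $X^*(T)/\ker\xi$ embeds in $\Lambda$, so it is torsion-free. It is therefore the character lattice of a subtorus $S_\xi\subset T$. A character $\chi$ of $T$ is trivial on $S_\xi$ if and only if $\xi(\chi)=0$. In particular, $S_\xi\ne1$ if $\xi\ne0$.

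**Lemma 3.** *Let a torus $T$ act on an affine variety $X$. Let $K\in D_T(X)$, $\xi\in\mathfrak t$ and $S=S_\xi$. Then restriction to the fixed locus $X^S$ gives an isomorphism*
$$H^*_{T,c}(X,K)_\xi\ \xrightarrow{\ \sim\ }\ H^*_{T,c}(X^S,K|_{X^S})_\xi .$$

*Proof.* Choose generators $f_1,\dots,f_r$ of the algebra $k[X]$ that are $T$-eigenvectors, with weights $\chi_1,\dots,\chi_r$. Then $X^S$ is the common zero set of those $f_i$ with $\xi(\chi_i)\ne0$. Imposing these equations one at a time, we cut $X\smallsetminus X^S$ into finitely many locally closed $T$-stable pieces $V$. On each piece, some $f_i$ with $\xi(\chi_i)\neq0$ vanishes nowhere.

This $f_i$ trivializes the line bundle on $[V/T]$ attached to $\chi_i$. So the class $\chi_i\in R$ pulls back to zero in $H^2([V/T])$, and hence annihilates $H^*_{T,c}(V,K|_V)$. But $\chi_i$ is a unit in $R_\xi$. Therefore $H^*_{T,c}(V,K|_V)_\xi=0$. The lemma follows from the long exact sequences for an open subset and its closed complement. ∎

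## 4. The use of cuspidality

We return to $\Gamma=G'\times Z$ acting on $G$. Fix a maximal torus $T'\subset G'$ and put $T=T'\times Z$.

**Proposition 4.** *Let $A$ be a perverse sheaf satisfying (C1) and (C2), and let $F\in D_\Gamma(G)$. Then $H^*_{T,c}(G,A\otimes F)$ is finite-dimensional.*

*Proof.* This is a finitely generated $R$-module. By the Nullstellensatz, it suffices to show that its localization at each $\xi\ne0$ vanishes. Fix such a $\xi$ and put $S=S_\xi\neq1$. If the fixed locus $G^S$ is empty, Lemma 3 gives the vanishing.

Suppose that $S$ fixes some $g\in G$. For $(t,z)\in S$, the element $z^n=gtg^{-1}t^{-1}$ then lies in the finite group $Z\cap G'$. So the image of $S$ in $Z$ is finite and connected, hence trivial. Thus $S$ is a nontrivial subtorus of $T'$, acting by conjugation. It is not central, because $G'$ is semisimple. Consequently
$$L=G^S=Z_G(S)$$
is a Levi subgroup of a parabolic subgroup $P\neq G$.

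Since $L$ contains $T'$ and $Z$, both $P$ and $L$ are $T$-stable, and the projection $\pi:P\to L$ is $T$-equivariant. Also $P^S=L$. Define
$$K=A|_P\otimes\pi^*(F|_L)\in D_T(P).$$
As $\pi$ is the identity on $L$, we have $K|_L=(A\otimes F)|_L$ in $D_T(L)$. Applying Lemma 3 to $G$ and then to $P$ gives
$$H^*_{T,c}(G,A\otimes F)_\xi\ \cong\ H^*_{T,c}(L,K|_L)_\xi\ \cong\ H^*_{T,c}(P,K)_\xi .$$
By the projection formula and (C2),
$$\pi_!K=(\operatorname{res}_PA)\otimes F|_L=0 .$$
Hence $H^*_{T,c}(P,K)=H^*_{T,c}(L,\pi_!K)=0$. ∎

## 5. Proof of Theorem B

**Part 1.** Let $c:G\to\mathrm{pt}$, and put $M=c_!(A\otimes\mathbb DF)\in D_\Gamma(\mathrm{pt})$. By Verdier duality, the space
$$H^j(M)=H^j_c(G,A\otimes\mathbb DF)$$
is dual to $\operatorname{Hom}(A,F[-j])$. It vanishes

* for $j>0$, because $A$ and $F$ are perverse;
* for $j=0$, by hypothesis;
* for $j<-d$, by Lemma 1.

So $H^*(M)$ is concentrated in degrees $-d,\dots,-1$. By Proposition 4 applied to $\mathbb DF$, the space $H^*_T(M)$ is finite-dimensional. If $M$ were nonzero, Lemma 2 would give $H^j(M)\ne0$ for some $j\ge -d+d=0$, a contradiction. Hence $M=0$, and $\operatorname{Hom}(A,F[i])=0$ for all $i$.

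**Part 2.** Let $\iota:Y\to G$ be the inclusion, and put $C=\iota_*\iota^*A$. Each perverse cohomology sheaf $F$ of $C$ is $\Gamma$-equivariant and supported on $Y$. Since $A$ is simple, a nonzero morphism $A\to F$ would be injective, and would force the support of $A$ into $Y$. Thus $\operatorname{Hom}(A,F)=0$. By part 1, $\operatorname{Hom}(A,F[i])=0$ for all $i$.

The complex $C$ is a finite iterated extension of shifts of its perverse cohomology sheaves. So $\operatorname{Hom}(A,C)=0$. By adjunction,
$$\operatorname{Hom}(\iota^*A,\iota^*A)=\operatorname{Hom}(A,C)=0 .$$
Therefore $\iota^*A=0$. This proves Theorem B, and with it Theorem A. ∎

**Example.** Both degree estimates are sharp. Let $G=SL_2$ with $\operatorname{char}k\ne2$, and let $A$ be the cuspidal character sheaf attached to the regular unipotent class $\Sigma\cong(\mathbb A^2\smallsetminus0)/\{\pm1\}$. Then $\operatorname{Hom}(A,A[i])=H^i(\Sigma,\Lambda)$. This is nonzero exactly for $i=0$ and $i=3=\dim G$.

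## References

[AB] M. F. Atiyah and R. Bott, *The moment map and equivariant cohomology*, Topology 23 (1984), 1–28.

[BBD] A. Beilinson, J. Bernstein and P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

[Be] K. Behrend, *The Lefschetz trace formula for algebraic stacks*, Invent. Math. 112 (1993), 127–149.

[BL] J. Bernstein and V. Lunts, *Equivariant sheaves and functors*, Lecture Notes in Math. 1578, Springer, 1994.

[BY] R. Bezrukavnikov and A. Yom Din, *On parabolic restriction of perverse sheaves*, arXiv:1810.03297.

[De] P. Deligne, *Applications de la formule des traces aux sommes trigonométriques*, in SGA 4½, Lecture Notes in Math. 569, Springer, 1977.

[GKM] M. Goresky, R. Kottwitz and R. MacPherson, *Equivariant cohomology, Koszul duality, and the localization theorem*, Invent. Math. 131 (1998), 25–83.

[Gu] S. Gunningham, *A derived decomposition for equivariant D-modules*, arXiv:1705.04297.

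[LO] Y. Laszlo and M. Olsson, *The six operations for sheaves on Artin stacks II: adic coefficients*, Publ. Math. IHÉS 107 (2008), 169–210.

[L1] G. Lusztig, *Character sheaves*. I, Adv. Math. 56 (1985), 193–237; II, Adv. Math. 57 (1985), 226–265; V, Adv. Math. 61 (1986), 103–155.

[L2] G. Lusztig, *On the cleanness of cuspidal character sheaves*, Moscow Math. J. 12 (2012), 621–631; arXiv:1101.0752.

[L3] G. Lusztig, *A survey of character sheaves*, arXiv:2606.13545.

[Os] V. Ostrik, *A remark on cuspidal local systems*, Adv. Math. 192 (2005), 218–224; arXiv:math/0312195.

[RR] L. Rider and A. Russell, *Perverse sheaves on the nilpotent cone and Lusztig's generalized Springer correspondence*, arXiv:1409.7132.

[Sh] T. Shoji, *Character sheaves and almost characters of reductive groups*, I and II, Adv. Math. 111 (1995), 244–313 and 314–354.
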